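\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MonThm}{Theorem}
\newtheorem{MonCoro}[MonThm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ha}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\f}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Fl}{\mathcal F}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Ad}{Ad}
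\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}

\title[Clifford--Klein forms of finite volume]{An obstruction to the existence of Clifford--Klein forms of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G/H$ be a reductive homogeneous space of a semisimple Lie group. We prove that, if $G/H$ has a quotient of finite volume, then almost every point of the flag variety of $G$ lies in a Bruhat cell whose normal space is identified with a horospherical subalgebra of $H$. No assumption is made on the discrete group, not even finite generation. It follows that many spaces have no quotient of finite volume, among them $\SL(n,\R)/\SO(p,q)$ for $p,q\geq 2$ and most quotients of a complex simple group by a real form.

We also prove the higher rank analog of a conjecture of Tholozan: if $j$ is discrete and faithful and $j\times\rho(\Gamma)$ acts properly with finite covolume on a simple Lie group of rank at least $2$, then $j(\Gamma)$ is a lattice and $\rho$ is bounded. Both results come from a non-divergence estimate which holds on every Clifford--Klein form.
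\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Non-Riemannian Clifford--Klein forms of finite volume}

Let $G$ be a semisimple Lie group and $H$ a reductive subgroup. A \emph{Clifford--Klein form} of $X=G/H$ is a quotient $\Gamma\backslash X$ by a discrete subgroup of $G$ acting properly discontinuously. It inherits a volume form from $X$. When $H$ is compact, the forms of finite volume correspond to the lattices of $G$. They always exist, and their structure is well understood.

When $H$ is not compact, two basic problems are open. The first is to decide which spaces have a form of finite volume. The second is to describe these forms. In his work on the volume of quotients of $\SO_0(n,1)$, Tholozan \cite[\S5.1]{ThoAdS} points out that $\Gamma$ is not even known to be finitely generated. He conjectures that a subgroup of $\SO_0(n,1)\times\SO_0(n,1)$ acting properly on $\SO_0(n,1)$ with finite covolume is the graph of a representation of a lattice.

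Much more is known about \emph{compact} forms. There are obstructions coming from cohomological dimension and characteristic classes \cite{Kob89,KO90}, from the cohomological nature of the volume \cite{ThoCK,Mor17}, from coarse geometry \cite{KT} and from homotopy theory \cite{KMT}. All these arguments use the fundamental class of a closed manifold or the word metric of a cocompact group. Neither is available in finite volume, since nothing is known about the ends of the quotient.

The purpose of this paper is to introduce a method which needs no information on the ends.

\subsection*{Statement of the results}

Let $\fb$ be a maximal split abelian subalgebra of $\h$. We call $Y\in\h$ \emph{generic} if it is conjugate under $H$ to an element of $\fb$ whose centralizer in $\g$ is that of $\fb$. Let $\g_+(Y)$ be the sum of the eigenspaces of $\operatorname{ad}Y$ with positive eigenvalue, and $\h_+(Y)=\h\cap\g_+(Y)$. If $\p$ is a minimal parabolic subalgebra of $\g$, then so is
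\[\p_Y=\lim_{t\to+\infty}\Ad(e^{tY})\p~.\]

\begin{MonThm}\label{t:Main}
Assume that $G/H$ has a Clifford--Klein form of finite volume. Then, for almost every minimal parabolic subalgebra $\p$ of $\g$, there is a generic element $Y\in\h$ such that
\[\g_+(Y)=\h_+(Y)\oplus\big(\Ad(z)\p_Y\cap\g_+(Y)\big)\]
for all $z$ in the centralizer of $Y$ in $G$.
\end{MonThm}

The conclusion does not involve $\Gamma$, and can be tested by linear algebra. Here are some families for which it fails.

\begin{MonCoro}\label{c:Table}
The following spaces $G/H$ have no Clifford--Klein form of finite volume. (Here $p\geq q\geq1$, and in the first four lines $H$ is embedded as a diagonal block.)
\begin{center}
\upshape
\begin{tabular}{c|c|c|c}
 & $G$ & $H$ & Conditions\\ \hline
(1) & $\SL(n,\C)$ & $\SU(p,q)$ & $n\geq p+q$\\
(2) & $\SL(n,\Ha)$ & $\Sp(p,q)$ & $n\geq p+q$\\
(3) & $\SL(n,\R)$ & $\SO(p,q)$ & $n\geq p+q$, $q\geq2$\\
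(4) & $\SL(n,\K)$ & $\Sp(2m,\K)$ & $n>2m\geq 2$, $\K=\R$ or $\C$\\
(5) & $\Sp(2p+2q,\R)$ & $\U(p,q)$ & $q\geq2$\\
(6) & $\SO^*(2p+2q)$ & $\U(p,q)$ & $q\geq2$, or $p$ even\\
(7) & $\SO_0(n,n)$ & $\SO(n,\C)$ & $n\geq4$\\
(8) & $E_{6(-26)}$ & $F_{4(-20)}$ & \\
(9) & complex simple & non-compact real form & see below
\end{tabular}
\end{center}
In line \textup{(9)}, $H$ is not locally isomorphic to $\SL(k,\Ha)$, $\SO(2k-1,1)$ or $E_{6(-26)}$.
\end{MonCoro}

The restrictions cannot all be removed: $\SO^*(8)/\U(3,1)$ and $\SO(8,\C)/\SO(7,1)$ have compact quotients (see \cite{KY05}).

Our second result concerns the action of $G\times G$ on $G$ by left and right multiplication. It is the analog in higher rank of Tholozan's conjecture and of his volume formula.

\begin{MonThm}\label{t:Group}
Let $G$ be a connected simple Lie group with trivial center and real rank at least $2$. Let $j$ and $\rho$ be two representations of a group $\Gamma$ into $G$, with $j$ discrete and faithful. Then $j\times\rho(\Gamma)$ acts properly discontinuously on $G$ with finite covolume if and only if $j(\Gamma)$ is a lattice and $\rho(\Gamma)$ is relatively compact.

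In that case, $\Gamma$ is finitely generated and
\[\Vol\big(j\times\rho(\Gamma)\backslash G\big)=\Vol\big(j(\Gamma)\backslash G\big)~.\]
\end{MonThm}

In rank one, the hypothesis on $j$ is automatic for torsion-free groups, up to switching the factors \cite{Kas08}. In higher rank it is needed. For instance, the product of a lattice of $\U(n,1)$ and a lattice of $\SO_0(2n,1)$, both cocompact, acts properly and cocompactly on $\SO_0(2n,2)$.

In both theorems, compactness is replaced by the following estimate. Let $K$ be a maximal compact subgroup of $G$. By a \emph{radial density} we mean a continuous, compactly supported, bi-$K$-invariant function on $G$ which is non-negative and has integral $1$.

\begin{MonThm}\label{t:NonDiv}
Let $M=\Gamma\backslash G/H$ be any Clifford--Klein form and $\varphi$ a radial density. There is a constant $C$ such that, for every radial density $\nu$ and every measurable set $E\subset M$, the image in $M$ of the probability measure $(\nu*\varphi)\,dg$ gives $E$ a mass at most $C\sqrt{\Vol(E)}$.
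\end{MonThm}

The constant does not depend on $\nu$. When $M$ has finite volume, thickened $K$-orbits therefore cannot escape to infinity in $M$, however far away they are in $G/H$.

These results do not settle the two problems in general. The condition of Theorem \ref{t:Main} is not sufficient, and it says nothing about anti-de Sitter spaces. We come back to this in section \ref{s:Questions}.

\subsection*{Other approaches}

For most of the spaces in Corollary \ref{c:Table}, the absence of \emph{compact} forms follows from the works cited above. The new point is the passage to finite volume.

Some obstructions constrain all proper actions, and hence apply in finite volume. This is the case of the Calabi--Markus phenomenon \cite{CM62,Kob89} and of Benoist's theorem \cite{Ben96}. They require the real rank of $H$ to be large, and only reach some extreme values of the parameters in our table. Morita \cite{Mor21} states the finite volume problem and observes that one of his obstructions extends to it.

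The work closest in spirit to ours is that of Margulis \cite{Mar97}, who integrates matrix coefficients of $L^2(\Gamma\backslash G)$ along $H$. His argument is based on their decay and applies to small subgroups $H$. We also integrate along $H$, but we use the Poisson representation of positive harmonic functions, and our condition is effective for large subgroups. The condition itself is a real counterpart of the Levi-movability of Belkale--Kumar \cite{BK06} and of Ressayre's well-covering pairs \cite{Res10}, which were introduced for branching problems.

\subsection*{Organization of the paper}

Section \ref{s:Cells} fixes the notation and restates Theorem \ref{t:Main} in terms of Bruhat cells. Section \ref{s:Examples} deduces Corollary \ref{c:Table}. We prove Theorem \ref{t:NonDiv} in section \ref{s:NonDiv} and Theorem \ref{t:Group} in section \ref{s:Group}. Section \ref{s:Proof} contains the proof of Theorem \ref{t:Main}, and section \ref{s:Questions} some open questions.

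\section{Admissible cells}\label{s:Cells}

\subsection{Conventions}

The group $G$ is a connected linear semisimple Lie group, with Cartan involution $\theta$, Cartan decomposition $\g=\mathfrak k\oplus\mathfrak s$ and maximal compact subgroup $K$. The subgroup $H$ is closed, $\theta$-stable, and has finitely many connected components. Replacing it by its identity component affects neither properness nor finiteness of the volume, so we assume that it is connected. We set $K_H=K\cap H$ and denote by $x_0$ the base point of $X=G/H$.

Measures are normalized so that $\int_G=\int_X\int_H$, and so that on $M=\Gamma\backslash X$ we have $\int_M\sum_\gamma f(\gamma x)\,dx=\int_Xf$. Compact groups have volume $1$.

Let $\fb$ be a maximal abelian subspace of $\h\cap\mathfrak s$, contained in a maximal abelian subspace $\fa$ of $\mathfrak s$. The word \emph{root} refers to the action of $\fa$ on $\g$, and the word \emph{weight} to the action of $\fb$. We write $\g_\lambda$ for the weight spaces and $\h_\lambda=\h\cap\g_\lambda$.

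\subsection{Facets and cells}

The kernels of the non-zero weights of $\g$ cut $\fb$ into finitely many relatively open convex cones, which we call \emph{facets}. The open ones are the \emph{chambers}. A facet $\f$ gives a decomposition
\[\g=\g_-\oplus\g_0\oplus\g_+\]
according to the sign of the weights on $\f$. We set $\h_+=\h\cap\g_+$. Let $Z$ be the centralizer of $\f$ in $G$, $K_Z=K\cap Z$ and $N_-=\exp\g_-$.

Let $\Fl$ be the flag variety of $G$, seen as the set of minimal parabolic subalgebras. The parabolic subgroup $ZN_-$ has finitely many orbits in $\Fl$, which we call the \emph{cells} of $\f$. By the Bruhat decomposition, each cell $\mathcal C$ has a point $\p$ containing $\fa$. The points of $\mathcal C$ containing $\f$ form a single $Z$-orbit, on which $K_Z$ is transitive. Thus $N_-K_Z$ is transitive on $\mathcal C$. For $Y\in\f$, the map $\p\mapsto\p_Y$ retracts $\mathcal C$ onto this $Z$-orbit. The normal space to $\mathcal C$ at a point $\p$ containing $\f$ is $\g_+/(\p\cap\g_+)$.

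\begin{defi}
A cell $\mathcal C$ of a chamber is \emph{admissible} if
\[\g_+=\h_+\oplus(\p\cap\g_+)\]
for every $\p\in\mathcal C$ containing $\fb$.
\end{defi}

Theorem \ref{t:Main} is then equivalent to the following statement.

\begin{theo}\label{t:MainBis}
If $G/H$ has a Clifford--Klein form of finite volume, then the $H$-translates of the admissible cells cover a subset of full measure of $\Fl$.
\end{theo}

\begin{ex}
Let $G=G'\times G'$ and let $H$ be the diagonal. A chamber determines two opposite minimal parabolic subalgebras $\p^+$ and $\p^-$ of $\g'$. The cell of $(\p^+,\p^-)$ is admissible, and its $H$-translates fill the set of all pairs of opposite flags.
\end{ex}

Let $\p$ contain $\fb$ and lie in an admissible cell. For every weight $\lambda$ which is positive on the chamber, we have
\begin{equation}\label{e:Weight}
\g_\lambda=\h_\lambda\oplus(\p\cap\g_\lambda)~.
\end{equation}
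Denote by $\tau_\p$, $\tau_\g$ and $\tau_\h$ the linear forms on $\fb$ given by half the trace on $\p$, $\g_+$ and $\h_+$. Since $\p\cap\g_{-\lambda}$ has the same dimension as $\g_\lambda/(\p\cap\g_\lambda)$, equation \eqref{e:Weight} implies
\begin{equation}\label{e:Trace}
\tau_\p=\tau_\g-2\tau_\h~.
\end{equation}

\section{Spaces with no quotient of finite volume}\label{s:Examples}

We now deduce Corollary \ref{c:Table} from Theorem \ref{t:MainBis}. In the classical cases, the non-zero weights of $\fb$ on the standard representation $V$ of $G$ are $\pm t_1,\dots,\pm t_r$, where the $t_i$ are coordinates on $\fb$. Given a chamber, we can relabel them and change their signs so that $t_1>\dots>t_r>0$ on it. We write $V=V_-\oplus V_0\oplus V_+$ according to the sign of the weights.

\subsection{When no cell is admissible}

Assume that $\p$ lies in an admissible cell. We may take $\p$ to contain $\fa$.

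\subsubsection*{Lines (1), (2) and (8)}
The space $\g_{2t_1}$ is a single root space, isomorphic to the complex numbers, the quaternions or the octonions. (In line (8), $2t_1$ denotes the highest weight.) The subspace $\h_{2t_1}$ consists of its imaginary elements. But $\p$ either contains a root space or meets it trivially. This contradicts \eqref{e:Weight}.

\subsubsection*{Line (4)}
Here $\h_{t_1}=0$ and $\h_{2t_1}=\g_{2t_1}$. So $\p$ contains $\g_{t_1}$ and meets $\g_{2t_1}$ trivially. This is absurd, because $V_0\neq0$ implies $[\g_{t_1},\g_{t_1}]=\g_{2t_1}$.

\subsubsection*{Line (6)}
Set $n=p+q$. In the usual coordinates on $\fa$, the half sum of positive roots of $\SO^*(2n)$ is $\sum_{i\leq n/2}(2n+1-4i)t_i$, and $\fb$ is spanned by the first $q$ coordinate vectors. For $\U(p,q)$ we have
\begin{equation}\label{e:Upq}
2\tau_\h=\sum_{i=1}^q(2n+2-4i)\,t_i~.
\end{equation}
Hence $\tau_\p=-\sum_{i\leq q}t_i$. On the other hand, the coefficients of $\tau_\p$ are, up to sign, $q$ distinct numbers among the $2n+1-4i$, $i\leq n/2$. This forces $q=1$ and $n$ even.

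\subsubsection*{Line (9)}
We have $\g_\lambda=\h_\lambda\otimes\C$, so that $\tau_\g=2\tau_\h$ and $\tau_\p=0$. The half sum of the roots of $\p$ vanishes on no coroot, so $\fb$ contains no coroot of $\g$. In other words, a maximally split Cartan subalgebra of $\h$ has no real root. It is then also maximally compact, and all Cartan subalgebras of $\h$ are conjugate \cite[\S VI.7]{Knapp}. The non-compact real forms with this property are the three that we excluded.

\subsection{When the admissible cells miss an open set}

In the remaining cases, $H$ preserves an auxiliary quadratic form $Q$ on $V$, for which $V_-$ is isotropic. We see points of $\Fl$ as flags $F_1\subset F_2\subset\cdots$ in $V$, and consider the set of those for which $Q$ is positive definite on $F_d$, for a suitable $d$. This set is open, non-empty and $H$-invariant. If there is a quotient of finite volume, it therefore meets an admissible cell.

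Take a flag in this intersection. Let $\p$ be its limit under $e^{tY}$, with $Y$ in the chamber, and let $\lambda_k$ be the weight of $\fb$ on the $k$-th successive quotient of the limit flag. The limit of $F_d$ is spanned by the components of highest weight of the vectors of $F_d$. Since $F_d\cap V_-=0$, we get
\begin{equation}\label{e:Positive}
\lambda_k\geq0\quad\text{for }k\leq d~.
\end{equation}

\subsubsection*{Line (3)}
Take $Q$ of signature $(n-q,q)$ and $d=n-q$. By \eqref{e:Positive}, the limit flag contains $V_+\oplus V_0$. So $\p$ contains $\operatorname{Hom}(V_-,V_+)$, and in particular $\g_{t_1+t_2}$. Since $\h_{t_1+t_2}\neq0$, this contradicts \eqref{e:Weight}.

\subsubsection*{Line (5)}
Set $n=p+q$. Then $V=\C^n$ carries a Hermitian form of signature $(p,q)$, whose imaginary part is the symplectic form. Let $Q$ be its real part and $d=p$. We have $\tau_\g=\sum(2n+3-4i)t_i$, so \eqref{e:Trace} and \eqref{e:Upq} give
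\[\sum_{k=1}^n(n+1-k)\lambda_k=\sum_{i=1}^qt_i~.\]
For each $i$, exactly two of the $\lambda_k$ are equal to $\pm t_i$. The equation says that they are consecutive, with $\lambda_k=t_i$ and $\lambda_{k+1}=-t_i$. By \eqref{e:Positive}, $k\geq p$. We thus find $q$ disjoint pairs in $\{p,\dots,p+q\}$, which forces $q\leq1$.

\subsubsection*{Line (7)}
Here $V=\C^n$ with the form $\operatorname{Re}\sum z_k^2$. Take $Q=\operatorname{Im}\sum z_k^2$, which is positive on the isotropic subspace $e^{i\pi/4}\R^n$, and $d=n-1$. We have $r=\lfloor n/2\rfloor$, $\tau_\g=\sum(2n+1-4i)t_i$ and $2\tau_\h=\sum(2n-4i)t_i$. Therefore
\[\sum_{k=1}^{n}(n-k)\lambda_k=\sum_{i=1}^rt_i~,\]
where $\lambda_n$ is only defined up to sign. Again exactly two of the $\lambda_k$ are equal to $\pm t_i$. By \eqref{e:Positive}, they must be $\lambda_{n-1}$ and $\lambda_n$. Hence $r\leq1$ and $n\leq3$.

\medskip
This proves Corollary \ref{c:Table}.

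\section{Non-divergence of radial measures}\label{s:NonDiv}

Let $\A$ be the convolution algebra of real, continuous, compactly supported, bi-$K$-invariant functions on $G$. By a theorem of Gelfand, $\A$ is commutative (see \cite[Ch.~IV]{Helgason}). Using a cut-off, one sees that its elements also commute with continuous bi-$K$-invariant functions of arbitrary support. We write $\check\nu(g)=\nu(g^{-1})$.

Fix a Clifford--Klein form $M=\Gamma\backslash X$. For $\varphi\in\A$, set
\[S\varphi(gx_0)=\sum_{\gamma\in\Gamma}\int_H\varphi(\gamma gh)\,dh~.\]
Since the action is proper, $S\varphi$ is a continuous and compactly supported function on $M$. In particular it is bounded. It is the density of the image of $\varphi\,dg$ in $M$.

The group $G$ does not act on $M$. Nevertheless, the algebra $\A$ behaves as if it did.

\begin{lem}\label{l:Adjoint}
For all $\nu,\varphi,\psi\in\A$, we have in $L^2(M)$
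\[\langle S(\nu*\varphi),S\psi\rangle=\langle S\varphi,S(\check\nu*\psi)\rangle~.\]
\end{lem}

\begin{proof}
Define
\[c_{\varphi,\psi}(s)=\int_G\int_H\varphi(g)\,\psi(sgh)\,dh\,dg~.\]
This function is continuous and bi-$K$-invariant, and unfolding gives $\langle S\varphi,S\psi\rangle=\sum_\gamma c_{\varphi,\psi}(\gamma)$. By two changes of variables and commutativity,
\[c_{\nu*\varphi,\psi}=c_{\varphi,\psi}*\check\nu=\check\nu*c_{\varphi,\psi}=c_{\varphi,\check\nu*\psi}~.\]
It remains to sum over $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:NonDiv}]
The function $S(\check\nu*\nu*\varphi)$ is a probability density on $M$. By Lemma \ref{l:Adjoint},
\[\|S(\nu*\varphi)\|_2^2=\langle S\varphi,S(\check\nu*\nu*\varphi)\rangle\leq\|S\varphi\|_\infty~.\]
The Cauchy--Schwarz inequality gives the result, with $C=\|S\varphi\|_\infty^{1/2}$.
\end{proof}

\section{Quotients of a Lie group of higher rank}\label{s:Group}

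In this section, $G$ is as in Theorem \ref{t:Group}. Fix a compact, symmetric, bi-$K$-invariant neighbourhood $\Omega$ of the identity, and set
\[v(g)=\vol(Kg\Omega)~.\]
Write $g\in Ke^{T}K$ with $T$ in the closed positive Weyl chamber of $\fa$, and set $|g|=\|T\|$. Recall that, up to multiplicative constants, $v(g)$ is the exponential of the sum of the positive roots of $T$, counted with multiplicity. The same exponential bounds the Jacobian of the Cartan decomposition. Thus $v$ varies by a bounded factor on each set $\Omega g\Omega$, and $e^{-\varepsilon|g|}/v(g)$ is integrable on $G$ for all $\varepsilon>0$.

\begin{lem}\label{l:Diverge}
If $j\times\rho(\Gamma)$ acts properly discontinuously on $G$ with finite covolume, then $\sum_{\gamma\in\Gamma}1/v(j(\gamma))=+\infty$.
\end{lem}

\begin{proof}
Let $\varphi$ be a symmetric radial density on $G$, and $\nu_k$ a sequence of radial densities whose supports leave every compact set. The map $(g,h)\mapsto gh^{-1}$ sends the density $(\nu_k\otimes\varphi)*(\varphi\otimes\varphi)$ on $G\times G$ to a bi-$K$-invariant probability measure $m_k$ on $G$. By Theorem \ref{t:NonDiv} applied to $G\times G$, there is a compact set $B\subset G$ such that, for all $k$,
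\begin{equation}\label{e:Half}
\sum_{\gamma\in\Gamma}m_k\big(j(\gamma)B\rho(\gamma)^{-1}\big)\geq\frac12~.
\end{equation}

Let $a,b\in G$. For $g\in Ka\Omega$, the set $g\Omega Bb^{-1}$ contains a left $K$-translate of $aBb^{-1}$. Therefore
\[v(a)\,m_k(aBb^{-1})\leq\int_Gm_k(g\Omega Bb^{-1})\,dg=\vol(\Omega B)~.\]
So the term of index $\gamma$ in \eqref{e:Half} is at most $\vol(\Omega B)/v(j(\gamma))$. It also tends to $0$ when $k\to\infty$. If the series converged, dominated convergence would contradict \eqref{e:Half}.
\end{proof}

The next lemma is a form of Quint's growth gap theorem \cite{Qui03}. We include a proof for completeness.

\begin{lem}\label{l:Gap}
If $\Lambda$ is a discrete subgroup of $G$ of infinite covolume, then $\sum_{\lambda\in\Lambda}1/v(\lambda)<+\infty$.
\end{lem}

\begin{proof}
Since $G$ is simple of higher rank, there is $\varepsilon>0$ such that, in a unitary representation without invariant vectors, the coefficients of $K$-invariant vectors are $O(e^{-\varepsilon|g|})$ \cite{Cow79,Oh02}. Apply this in $L^2(\Lambda\backslash G)$ to the periodization of the indicator function of $\Omega$. Its coefficient is
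\[c(g)=\sum_{\lambda\in\Lambda}\vol\{s\in\Omega : sg\in\lambda\Omega\}~.\]
So $c/v$ is integrable on $G$. The contribution of $\lambda$ to its integral is at least a constant times $\vol(\Omega)^2/v(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Group}]
Assume that the action is proper with finite covolume. By the two lemmas, $j(\Gamma)$ is a lattice. In particular $\Gamma$ is finitely generated. By Margulis's superrigidity theorem \cite{Mar91}, either $\rho(\Gamma)$ is relatively compact, or $\rho=\alpha\circ j$ on a subgroup $\Gamma'$ of finite index, for some automorphism $\alpha$ of $G$.

Let us exclude the second case. Let $Y\in\fa$ be the sum of the positive coroots. There is $c\in G$ such that $\alpha(e^{tY})=ce^{tY}c^{-1}$ for all $t$. By Poincar\'e recurrence in $j(\Gamma')\backslash G$, we can find $\gamma_n\in\Gamma'$ with $j(\gamma_n)=u_ne^{t_nY}w_n$, where $t_n\to\infty$ and $u_n$, $w_n$ are bounded. Then $\gamma_n$ sends $w_n^{-1}c^{-1}\alpha(w_n)$ to $u_nc^{-1}\alpha(u_n)^{-1}$. Both sequences are bounded, which contradicts properness.

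Finally, assume that $\rho(\Gamma)$ lies in a maximal compact subgroup $K'$. The projection $G\to G/K'$ intertwines the actions of $j\times\rho$ and $j$. So the action is proper and has the same covolume as $j(\Gamma)$.
\end{proof}

\section{Proof of the obstruction}\label{s:Proof}

We now prove Theorem \ref{t:MainBis}. The idea is to run a radial random walk on $\Gamma\backslash G$. By Theorem \ref{t:NonDiv}, it can only go to infinity along the $H$-orbits. Following it in that direction produces harmonic functions on $G/K$ which are invariant under a horospherical subgroup. Their boundary measures are carried by cells, and these cells will turn out to be admissible.

\subsection{Harmonic functions}

We call a continuous right $K$-invariant function $\Phi$ on $G$ \emph{harmonic} if $\Phi*\nu=\Phi$ for every radial density $\nu$. Let $m$ be the $K$-invariant probability measure on $\Fl$, and $P(g,\cdot)=d(g_*m)/dm$ the Poisson kernel.

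\begin{theo}[Furstenberg \cite{Fur65}, Karpelevich \cite{Kar65}]
Every non-negative harmonic function can be written as
\[\Phi(g)=\int_\Fl P(g,\xi)\,d\beta(\xi)\]
for a unique finite positive measure $\beta$ on $\Fl$.
\end{theo}

We call $\beta$ the \emph{boundary measure} of $\Phi$. Its total mass is $\Phi(e)$. Uniqueness has two consequences. First, an inequality between non-negative harmonic functions implies the same inequality between their boundary measures. Second, $\Phi$ is invariant under left multiplication by $s\in G$ if and only if
\begin{equation}\label{e:Quasi}
s_*\beta=P(s,\cdot)\,\beta~.
\end{equation}

\begin{prop}\label{p:Structure}
Let $\f$ be a facet, and $\Phi$ a non-negative harmonic function which is left invariant under $N_-K_Z$. Let $\mathcal C$ be a cell of $\f$ on which the boundary measure has a non-zero restriction $\beta_{\mathcal C}$, and let $\Phi_{\mathcal C}$ be the harmonic function defined by $\beta_{\mathcal C}$. Then $\beta_{\mathcal C}$ has a smooth positive density on $\mathcal C$. Moreover, there are $\p\in\mathcal C$ containing $\fa$ and $c>0$ such that
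\begin{align*}
\Phi_{\mathcal C}(e^Yg)&=e^{-\kappa(Y)}\Phi_{\mathcal C}(g)&&\text{for }Y\in\f,\ g\in G~,\\
\Phi_{\mathcal C}(e^T)&\geq c\,e^{-\kappa(T)}&&\text{for }T\in\fa~,
\end{align*}
where $\kappa$ is the trace of $\fa$ on $\g_+/(\p\cap\g_+)$.
\end{prop}

\begin{proof}
The measure $\beta_{\mathcal C}$ satisfies \eqref{e:Quasi} for all $s$ in the group $N_-K_Z$, which is transitive on $\mathcal C$. So it is smooth and positive, and this property determines it up to a scalar.

Choose a system of positive roots containing those of $\g_+$. Let $N\supset N_-$ be the unipotent group defined by the negative roots. Choose $\p\in\mathcal C$ containing $\fa$ and the positive root spaces of $\g_0$. Then $\kappa$ is the sum of the positive roots which do not occur in $\p$. Denote by $N_\p$ the stabilizer of $\p$ in $N$ and set
\[\psi(g)=\int_{N/N_\p}P(n^{-1}g,\p)\,dn~.\]
This is a convergent Gindikin--Karpelevich integral \cite[Ch.~IV, \S6]{Helgason}. The function $\psi$ is left $N$-invariant. Replacing $g$ by $e^Tg$ multiplies $P(g,\p)$ by the exponential of the sum of the roots of $\p$ at $T$. Conjugation by $e^T$ divides $dn$ by the exponential of the sum of the \emph{positive} roots of $\p$. Hence
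\[\psi(e^Tg)=e^{-\kappa(T)}\psi(g)\quad\text{for }T\in\fa~.\]
The function $g\mapsto\int_{K_Z}\psi(kg)\,dk$ is harmonic and $N_-K_Z$-invariant, and its boundary measure is carried by $\mathcal C$. It is thus a positive multiple of $\Phi_{\mathcal C}$. The first formula follows, since $\f$ commutes with $K_Z$.

Now let $T\in\fa$ be dominant for $\g_0$. An element $k\in K_Z$ close to the identity can be written $k=nzn'$, where $n\in N$, $z$ centralizes $\fa$, $n'$ lies in the unipotent group of positive roots of $\g_0$, and the three factors are close to the identity. Then
\[\psi(ke^T)=e^{-\kappa(T)}\psi(ze^{-T}n'e^T)~,\]
and $ze^{-T}n'e^T$ stays in a compact set. This proves the inequality for such $T$.

To conclude, note that $T\mapsto\Phi_{\mathcal C}(e^T)$ is invariant under the Weyl group of $\g_0$. It is therefore enough to check that $-\kappa$ is dominant for $\g_0$. But $-\kappa$ is the trace on $\p\cap\g_+$ minus the trace on $\g_+$. The first trace is dominant, because $\p\cap\g_+$ is stable under the positive root spaces of $\g_0$. The second is a character of $\g_0$.
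\end{proof}

We will obtain harmonic functions as limits, using the next lemma. Its proof is a classical argument for commutative convolution algebras (compare \cite{Fog75}). Fix a radial density $\varphi$ with $\varphi(e)>0$, and let $p_k$ be its $k$-th convolution power.

\begin{lem}\label{l:Asymptotic}
For every radial density $\nu$, we have $\|p_k*\nu-p_k\|_1\to0$.
\end{lem}

\begin{proof}
Let $\eta$ be a radial density. Since $G$ is connected, for every large $l$ we can write $p_l=\varepsilon\eta+(1-\varepsilon)\eta'$, with $0<\varepsilon<1$ and $\eta'$ a radial density. Set $b_i=\binom ni\varepsilon^i(1-\varepsilon)^{n-i}$. By commutativity,
\[p_{ln}*(\eta-\eta')=\sum_{i=0}^{n+1}(b_{i-1}-b_i)\,\eta^{*i}*\eta'^{*(n+1-i)}~.\]
The $L^1$ norm of this function is at most $2\max_ib_i$, which tends to $0$. As $\|p_k*(\eta-p_l)\|_1$ is non-increasing in $k$, it also tends to $0$. Apply this to $\eta=\varphi*\nu$ and to $\eta=\varphi$, with the same $l$, and subtract.
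\end{proof}

\subsection{Following the random walk along $H$}

Let $M=\Gamma\backslash X$ be a Clifford--Klein form, and fix a non-negative function $\chi\in\A$. For $q\in\A$, set
\[F^q(g)=\int_Gq(s)\sum_{\gamma\in\Gamma}\chi(\gamma sg^{-1})\,ds~.\]
This function is bi-$K$-invariant. It satisfies $|F^q|\leq F^{|q|}$ and $F^q*\nu=F^{q*\nu}$, and
\begin{equation}\label{e:AlongH}
\int_HF^q(hg)\,dh=\int_Gq(s)\,S\chi(sg^{-1}x_0)\,ds\leq\|S\chi\|_\infty\|q\|_1~.
\end{equation}
For a suitable Lebesgue measure on $\fb$, the integration formula for the Cartan decomposition of $H$ gives
\begin{equation}\label{e:Polar}
\int_HF^q(hg)\,dh=\int_{K_H}\int_\fb F^q(e^Ykg)\,J(Y)\,dY\,dk~,
\end{equation}
where, on each chamber,
\[J(Y)=e^{\delta(Y)}\prod_{\lambda(Y)>0}\big(1-e^{-2\lambda(Y)}\big)^{\dim\h_\lambda}~,\qquad\delta(Y)=\sum_{\lambda(Y)>0}\dim(\h_\lambda)\,\lambda(Y)~.\]
The last formula defines a Lipschitz function $\delta$ on the whole of $\fb$, which is linear on each facet.

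For each facet $\f$, define
\[\Phi_k^\f(g)=\int_\f F^{p_k}(e^Yg)\,e^{\delta(Y)}\,dY~.\]
Here $dY$ is a Lebesgue measure on the linear span of $\f$ (a Dirac mass if $\f=\{0\}$).

\begin{lem}\label{l:Bound}
For every compact set $\Omega\subset G$, there is a constant $C$ such that
\[\int_\Omega\int_\f F^q(e^Yg)\,e^{\delta(Y)}\,dY\,dg\leq C\|q\|_1\]
for every facet $\f$ and every non-negative $q\in\A$.
\end{lem}

\begin{proof}
Let $D$ be the unit ball of $\fb$. Choose a non-negative $\omega\in\A$ such that $\check\omega\geq1$ on $\exp(D)\Omega$. For all $Y\in\fb$ and $T\in D$,
\[\int_\Omega F^q(e^Yg)\,dg\leq F^{q*\omega}(e^{Y+T})~.\]
At least half of the ball $Y+D$ lies at a definite distance from the walls, so $e^{\delta(Y)}\leq C'\int_DJ(Y+T)\,dT$. Finally, the sum map $\f\times D\to\fb$ sends $dY\,dT$ to a measure of bounded density. The integral is therefore at most a constant times $\int_\fb F^{q*\omega}(e^Y)J(Y)\,dY$. We conclude with \eqref{e:AlongH} and \eqref{e:Polar}.
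\end{proof}

After passing to a subsequence, we may thus assume that each sequence of measures $\Phi_k^\f\,dg$ converges weakly to a Radon measure $\Phi^\f$. By Lemmas \ref{l:Asymptotic} and \ref{l:Bound}, we have $\Phi^\f*\nu=\Phi^\f$ for every radial density $\nu$. So $\Phi^\f$ is a non-negative harmonic function.

\begin{lem}\label{l:Invariance}
Let $\f$ be a facet such that $\Phi^{\f'}=0$ for every facet $\f'$ contained in its boundary $\partial\f$. Then, for every $R$, the points of $\f$ at distance at most $R$ from $\partial\f$ do not contribute to the limit $\Phi^\f$. Moreover, $\Phi^\f$ is left invariant under $N_-K_Z$, and
\[\Phi^\f(e^Yg)=e^{-\delta(Y)}\Phi^\f(g)\quad\text{for }Y\in\f~.\]
\end{lem}

\begin{proof}
A point at distance at most $R$ from $\partial\f$ has the form $Y'+T$, where $Y'$ lies in a boundary facet $\f'$ and $T$ is orthogonal to $\f'$, of norm at most $R$. Absorb $e^T$ into the variable $g$. The contribution of these points on a compact subset of $G$ is then bounded by a constant times the sum of the integrals of the $\Phi_k^{\f'}$ on a larger compact set. This tends to $0$.

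For $Y_0\in\f$, we have
\[\Phi_k^\f(e^{Y_0}g)=e^{-\delta(Y_0)}\int_{\f+Y_0}F^{p_k}(e^Yg)\,e^{\delta(Y)}\,dY~.\]
The set $\f\smallsetminus(\f+Y_0)$ is at bounded distance from $\partial\f$, and the last formula of the lemma follows.

Invariance under $K_Z$ already holds for $\Phi_k^\f$. Let $n\in N_-$, and write $e^Yn=n_Ye^Y$. Then $n_Y$ tends to the identity when the distance from $Y\in\f$ to $\partial\f$ tends to infinity. Choose a non-negative $\chi'\in\A$ which is at least $1$ on a neighbourhood of the support of $\chi$, and let $F'$ be defined with $\chi'$ instead of $\chi$. Given $\varepsilon>0$, uniform continuity of $\chi$ gives
\[|F^{p_k}(e^Yng)-F^{p_k}(e^Yg)|\leq\varepsilon\,F'^{\,p_k}(e^Yg)\]
for all $k$ and $g$, as soon as $Y$ is far enough from $\partial\f$. Lemma \ref{l:Bound} applies to $F'$, so $\Phi^\f(ng)=\Phi^\f(g)$.
\end{proof}

We can now show that the random walk does not stay near the walls.

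\begin{prop}\label{p:Walls}
If $\f$ is not a chamber, then $\Phi^\f=0$.
\end{prop}

\begin{proof}
Let $\f$ be a counterexample of minimal dimension, and $\f^\perp\neq0$ its orthogonal in $\fb$. Let $\ell$ be the trace of $\fb$ on the algebra $\h_+$ attached to $\f$. Then $\delta\geq\ell$ on $\fb$, with equality on $\f$. Fix a radial density $\nu$. By Lemma \ref{l:Bound}, applied to all the chambers, the integrals
\[\int_{\f^\perp}e^{\ell(T)}\int_G\Phi_k^\f(e^Tg)\,\nu(g)\,dg\,dT\]
are bounded. The inner integral converges to $\Phi^\f(e^T)$. By Fatou's lemma,
\[\int_{\f^\perp}e^{\ell(T)}\,\Phi^\f(e^T)\,dT<+\infty~.\]
But Lemma \ref{l:Invariance} applies to $\f$, so Proposition \ref{p:Structure} bounds the integrand from below by a positive multiple of the exponential of a linear form. Such a function is not integrable on a non-zero vector space.
\end{proof}

\subsection{The cells that appear are admissible}

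Set
\[\Psi_k(g)=\int_HF^{p_k}(hg)\,dh~.\]
By Proposition \ref{p:Walls}, Lemma \ref{l:Invariance} applies to every chamber. The ratio $J/e^\delta$ is at most $1$ and tends to $1$ away from the walls. So \eqref{e:Polar} shows that $\Psi_k$ converges weakly to the harmonic function
\[\Psi(g)=\sum_{\f\text{ chamber}}\int_{K_H}\Phi^\f(kg)\,dk~.\]
By \eqref{e:AlongH}, $\Psi\leq\|S\chi\|_\infty$. For a cell $\mathcal C$ of a chamber $\f$, let $\beta_{\mathcal C}$ be the restriction to $\mathcal C$ of the boundary measure of $\Phi^\f$. The boundary measure of $\Psi$ is then
\begin{equation}\label{e:Boundary}
\sum_{\f,\,\mathcal C}\int_{K_H}k_*\beta_{\mathcal C}\,dk\ \leq\ \|S\chi\|_\infty\,m~.
\end{equation}

\begin{prop}\label{p:Admissible}
If $\beta_{\mathcal C}\neq0$, then $\mathcal C$ is admissible.
\end{prop}

\begin{proof}
Let $\kappa$ be as in Proposition \ref{p:Structure}. The function $\Phi^\f$ is the sum of the functions attached to its cells. By Lemma \ref{l:Invariance} and linear independence of exponentials, we have $\kappa=\delta$ on $\f$. In other words, an element $Y\in\f$ has the same trace on $\h_+$ and on $\g_+/(\p\cap\g_+)$, for any $\p\in\mathcal C$ containing $\fb$.

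The group $L=K_H\cap Z$ preserves $\mathcal C$ and $\beta_{\mathcal C}$. Consider the map
\[\pi:K_H\times_L\mathcal C\to\Fl~,\qquad(k,\xi)\mapsto k\xi~.\]
The Lie algebra of $K_H$ is the direct sum of that of $L$ and of $\{U+\theta U : U\in\h_+\}$. So the source has dimension $\dim\h_++\dim\mathcal C$, and $\pi$ is a submersion at $(k,\p')$ if and only if
\begin{equation}\label{e:Transverse}
\h_++\g_0+\g_-+\p'=\g~.
\end{equation}
By \eqref{e:Boundary}, $\pi$ sends a smooth positive measure to a measure of bounded density.

By Sard's theorem, \eqref{e:Transverse} holds at some point $\p'\in\mathcal C$. Write $\p'=\Ad(n)\p$, with $n\in N_-$ and $\p\supset\fb$. Then $\Ad(n^{-1})$ induces a surjective map
\[\h_+\to\g/(\g_0+\g_-+\p)=\g_+/(\p\cap\g_+)~.\]
Write its matrix in eigenbases of some $Y\in\f$. Since $n\in N_-$, an entry can be non-zero only if the eigenvalue at the source is at least the eigenvalue at the target. A non-zero term in a maximal minor thus gives an injection from the basis of the target to that of the source which does not decrease eigenvalues. All these eigenvalues are positive, and the two traces are equal. So this injection is a bijection, and $\dim\h_+$ is the codimension of $\mathcal C$.

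The source and the target of $\pi$ therefore have the same dimension $d$. If $\pi$ had a critical point, the ball of radius $r$ around it would have an image of volume $o(r^d)$, and the density of the image measure would be unbounded. Hence \eqref{e:Transverse} holds at every point of $\mathcal C$. At the points containing $\fb$, this and the equality of dimensions give $\g_+=\h_+\oplus(\p\cap\g_+)$.
\end{proof}

\subsection{End of the proof}

So far we have only used properness, and $\Psi$ could be zero. Assume now that $M$ has finite volume. Let $\mathcal U$ be the union of the $K_H$-translates of the admissible cells. By Proposition \ref{p:Admissible}, it carries the boundary measure of $\Psi$, whatever the choice of $\chi$.

Let $\varepsilon>0$. Choose a compact set $B\subset M$ whose complement has volume at most $\varepsilon$, and choose $\chi$ such that $S\chi\geq1$ on $B$. Set $u=\min(1,S\chi)$ and
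\[\Theta_k(g)=\int_Gp_k(s)\,u(sg^{-1}x_0)\,ds~.\]
By \eqref{e:AlongH}, $0\leq\Theta_k\leq\min(1,\Psi_k)$. By Theorem \ref{t:NonDiv}, $\Theta_k(e)\geq1-C\sqrt\varepsilon$ for $k\geq2$, where $C$ depends neither on $k$ nor on $\varepsilon$.

For every radial density $\nu$, the functions $\Theta_k*\nu$ are equicontinuous, and $\Theta_k*\nu-\Theta_k$ tends uniformly to $0$ by Lemma \ref{l:Asymptotic}. A subsequence of $\Theta_k$ thus converges locally uniformly to a non-negative harmonic function $\Theta\leq\min(1,\Psi)$. The boundary measure of $\Theta$ is bounded by $m$, is carried by $\mathcal U$, and has total mass $\Theta(e)$. Therefore
\[m(\mathcal U)\geq1-C\sqrt\varepsilon~.\]
Letting $\varepsilon$ go to $0$, we obtain Theorem \ref{t:MainBis}.

\section{Some open questions}\label{s:Questions}

\subsection{Which other obstructions survive in finite volume?}

The pseudo-Riemannian hyperbolic space $\SO_0(p,q+1)/\SO_0(p,q)$ satisfies the conclusion of Theorem \ref{t:Main} whenever $p>q$. Our method thus sees nothing of the divisibility conditions on $p$ which are necessary for compact quotients \cite{KMT}. The simplest case is the following.

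\begin{ques}
Is there a quotient of finite volume of the anti-de Sitter space $\SO_0(2k-1,2)/\SO_0(2k-1,1)$ for some $k\geq2$?
\end{ques}

\subsection{Finite generation}

Tholozan's question remains open for the spaces which do have quotients of finite volume. For group manifolds of higher rank, Theorem \ref{t:Group} leaves aside the groups for which neither projection is discrete and faithful. Products of lattices, as in the introduction, give examples of these which are not Zariski dense.

\begin{ques}
Let $G$ be a simple Lie group of real rank at least $2$. Can a Zariski dense subgroup of $G\times G$ act properly discontinuously on $G$ with finite covolume?
\end{ques}

\end{document}
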